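\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem,chngcntr}
\usepackage[colorlinks]{hyperref}

\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\newpar}{\subsection{\texorpdfstring{}{}}}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\shO}{\mathscr{O}}
\newcommand{\shA}{\mathscr{A}}
\newcommand{\shE}{\mathscr{E}}
\newcommand{\shG}{\mathscr{G}}
\newcommand{\shS}{\mathscr{S}}
\newcommand{\shT}{\mathscr{T}}
\newcommand{\shV}{\mathscr{V}}
\newcommand{\shW}{\mathscr{W}}
\newcommand{\derR}{\mathbf{R}}
\newcommand{\Ltensor}{\otimes^{\mathbf{L}}}
\DeclareMathOperator{\Sym}{Sym}
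\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Kodaira dimension and zeros of twisted one-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a smooth complex projective variety of general type, an integrable one-form with
values in an arbitrary line bundle has a zero, unless it is the differential of an
equivariant submersion from the universal cover to the disc. This extends a theorem
of Popa and Schnell, and classifies the regular foliations of codimension one on such
varieties. We deduce it from a result for all varieties of nonnegative Kodaira
dimension.
\end{abstract}

\maketitle

\section*{Introduction}

\newpar

The purpose of this article is to extend the following theorem to one-forms with
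values in a line bundle.

\begin{theorem}[Popa--Schnell {\cite[Theorem~2.1]{PS14}}] \label{thm:PS}
Let $f \colon X \to Y$ be a morphism from a smooth complex projective variety to an
abelian variety. Suppose that $dK_X - f^*A$ is effective, with $d \geq 1$ and $A$
ample. Then the pullback of any holomorphic one-form on $Y$ has a zero on $X$.
\end{theorem}

In particular, holomorphic one-forms on varieties of general type have zeros. This was
known earlier for canonically polarized varieties \cite{Zhang} and for minimal ones
\cite{HK}. Since then, Wei \cite{Wei} has proved a logarithmic version, Villadsen
\cite{Villadsen} has found a proof without Hodge modules, and Pietig \cite{Pietig} has
allowed $X$ to be K\"ahler. Structure theorems for varieties with nowhere vanishing
one-forms can be found in \cite{Church,Pietig}.

A \emph{twisted one-form} is a section $\omega \in H^0(X, \Omega_X^1 \otimes L)$, or
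equivalently a morphism $L^{-1} \to \Omega_X^1$, where $L$ is a line bundle. It is
\emph{integrable} if $\omega \wedge d\omega = 0$ in local trivializations of $L$. This
is automatic on surfaces, and also when $L^{-1}$ is pseudoeffective \cite{Demailly},
for instance when $L$ is trivial. An integrable form without zeros is the same as a
regular foliation of codimension one with normal bundle $L$.

Such forms do exist on varieties of general type. Suppose that
$y \colon \tilde X \to \DD$ is a nonconstant holomorphic map from the universal cover
to the unit disc, equivariant for a representation $\pi_1(X) \to \Aut \DD$. Then
$y^*\Omega_{\DD}^1$ descends to a line bundle $G$ on $X$, and $dy$ descends to a twisted
one-form $G \to \Omega_X^1$. We call the forms obtained in this way \emph{hyperbolic}.
The Poincar\'e metric shows that $G$ is nef and not numerically trivial, and that
$c_1(G)^2 = 0$. Kodaira fibrations and compact quotients of polydiscs give hyperbolic
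forms without zeros.

On surfaces of general type there are no other examples, by Brunella's classification
\cite{Brunella}. In higher dimension, Druel \cite{Druel} proved that for an integrable
form without zeros, either $L$ is pseudoeffective or $L^{-1}$ is nef; see also
\cite[Proposition~4.6 and Corollary~4.7]{Druel} for nefness results on varieties of
general type. The second alternative is described by the work of Touzet
\cite{Touzet13,Touzet16}. Our concern is the first alternative, of which
Theorem~\ref{thm:PS} treats the case $L = \shO_X$.

\newpar

The main result makes no assumption on the line bundle.

\begin{theorem} \label{thm:main}
Let $X$ be a smooth complex projective variety with $\kappa(X) \geq 0$, let $L$ be a
line bundle, and let $\omega \in H^0(X, \Omega_X^1 \otimes L)$ be integrable and without
zeros. Then exactly one of the following holds:
\begin{enumerate}[label=(\alph*)]
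\item $\omega$ is hyperbolic, and restricts to zero on the general fiber of the Iitaka
fibration.
\item $L$ is nef, and $\omega$ restricts to a nonzero form on the general fiber of the
Iitaka fibration.
\end{enumerate}
In particular, if $X$ is of general type, then $\omega$ is hyperbolic.
\end{theorem}

It follows that the abelian variety in Theorem~\ref{thm:PS} can be replaced by any
variety, and the trivial line bundle by any line bundle.

\begin{corollary} \label{cor:PS}
Let $f \colon X \to Y$ be a morphism of smooth complex projective varieties such that
$dK_X - f^*A$ is effective, with $d \geq 1$ and $A$ ample. If
$\omega \in H^0(Y, \Omega_Y^1 \otimes L)$ is integrable, then $f^*\omega$ either has a
zero or is hyperbolic. It always has a zero when $f^*L$ is pseudoeffective.
\end{corollary}

\begin{proof}
On a very general fiber of the Iitaka fibration, $f^*A$ has Iitaka dimension zero.
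Thus $f$ contracts that fiber, which excludes (b). If $f^*\omega$ is hyperbolic, then
$f^*L$ has negative degree with respect to any polarization, and so is not
pseudoeffective.
\end{proof}

\newpar

For varieties of general type, we obtain Brunella's classification in all dimensions.

\begin{corollary} \label{cor:foliation}
Let $\mathscr{F}$ be a regular foliation of codimension one on a smooth complex
projective variety $X$ of general type. Then one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item The leaves of $\mathscr{F}$ are the reduced fibers of a morphism
$g \colon X \to C$ onto a smooth curve, and $\deg K_C + \sum (1 - 1/m_i) > 0$, where
the $m_i$ are the multiplicities of the multiple fibers.
\item $\mathscr{F}$ is the pullback of a tautological foliation by a morphism
$X \to \DD^N/\Gamma$, where $N \geq 2$ and $\Gamma$ is an irreducible lattice.
\end{enumerate}
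\end{corollary}

\begin{proof}
We may assume that $\dim X \geq 2$. By Theorem~\ref{thm:main}, the conormal bundle $G$
is nef of numerical dimension one. When its Iitaka dimension is not one, (ii) holds by
\cite[Theorem~1]{Touzet16}.

Otherwise some $|kG|$ contains a pencil. The class $c_1(G)$ has square zero, and is
represented by a multiple of the pullback of the Poincar\'e area form. Hence $y$ is
locally constant on every member of $|kG|$, and the components of these members are
leaves. Distinct leaves are disjoint, so the moving part of the pencil has no base
points. Its Stein factorization is the morphism $g$. The inequality holds because $G$
is the pullback of the orbifold canonical class of $C$.
\end{proof}

For example, every foliation of codimension one on a simply connected variety of
general type is singular.

\newpar

Neither hypothesis of Theorem~\ref{thm:main} can be dropped. Let $C = \DD/\Gamma$ be a
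curve of genus $g \geq 2$. On the ruled surface $(\DD \times \PP^1)/\Gamma$, the
differential of the second projection is an integrable form without zeros. Its line
bundle has degree $2$ on the rulings and degree $2-2g$ on the diagonal section, so
neither (a) nor (b) holds.

Next, let $X = C \times C \times T$, where $T$ is an abelian surface with coordinates
$z_1,z_2$. Let $\Delta \subseteq C \times C$ be the diagonal, and put
$L = p_2^*K_C + 2\Delta$. Take one-forms $\alpha_1,\alpha_2$ on $C$ without common
zeros, and a fundamental bidifferential $b$, that is, a section of
$p_1^*K_C + p_2^*K_C + 2\Delta$ that is nowhere zero on $\Delta$. Then
\[
	b + dz_1 \otimes p_2^*\alpha_1 + dz_2 \otimes p_2^*\alpha_2
		\in H^0(X, \Omega_X^1 \otimes L)
\]
is a non-integrable form without zeros. Here $\kappa(X) = 2$, but $L$ again has degrees
$2$ and $2-2g$ on suitable curves.

One natural question is left open: we do not know whether a variety \emph{of general
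type} can carry a non-integrable twisted one-form without zeros.

\section*{Proof of the theorem}

\newpar \label{par:setup}

Unless stated otherwise, varieties are smooth, connected and projective. An
\emph{alteration} is a surjective, generically finite morphism. We often write line
bundles additively, and $D \preceq D'$ means that $D'-D$ is $\QQ$-linearly equivalent
to an effective $\QQ$-divisor. Projective bundles parametrize lines.

For curves, the theorem follows from uniformization, so let $n = \dim X \geq 2$, and fix
an ample class $H$. By the Frobenius theorem, there is an open covering $\{U_i\}$ of $X$,
with submersions $w_i \colon U_i \to \CC$ and frames $e_i$ of $L^{-1}$ such that
$\omega(e_i) = dw_i$. Locally on the overlaps,
\[
	w_i = g_{ij}(w_j) \quad \text{and} \quad e_i = g_{ij}'(w_j)\, e_j.
\]
Thus $L$ is flat on any variety that maps into a leaf. Moreover $c_1(L)^2 = 0$ in real
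cohomology, by Bott's theorem \cite{Bott}. If $L \cdot H^{n-1} = 0$, then $L$ is
numerically trivial by the Hodge index theorem. We are therefore in one of three cases:
\begin{enumerate}[label=(\Roman*)]
\item $L \cdot H^{n-1} < 0$;
\item $L$ is nef;
\item $L \cdot H^{n-1} > 0$, but $L$ is not nef.
\end{enumerate}

\newpar

Case (I) leads to (a) by known arguments. In case (II), we compare the Koszul complex
of $\omega$, which is exact, with a Koszul complex on a branched covering, which is
controlled by a vanishing theorem. The use of the Koszul complex goes back to
\cite{Zhang,HK}. The comparison with a branched covering is due to Viehweg and Zuo
\cite{VZ}, and its formulation through Hodge modules to Popa and Schnell
\cite{PS14,PS17}.

The main task is to show that case (III) forces $\kappa(X) = -\infty$. There we
construct a second twisted one-form $\xi \colon G \to \Omega_X^1$, which is hyperbolic,
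and we run the Koszul argument for $\omega$ and $\xi$ together. The line bundle $G$ has
the wrong sign for the usual vanishing theorems. However, the variations of Hodge
structure attached to $\xi$ show that an arbitrary power of $G$ costs only one
cohomological degree. Using two forms instead of one gains that degree back.

\newpar

We begin with two facts about hyperbolic forms. The first is an instance of Simpson's
construction of variations of Hodge structure; compare \cite{Touzet13,Druel}.

\begin{lemma} \label{lem:Simpson}
Let $\xi \colon G \to \Omega_X^1$ be a nonzero morphism from a line bundle with
$G \cdot H^{n-1} > 0$ and $G^2 \cdot H^{n-2} \geq 0$. Then $\xi$ is hyperbolic.
\end{lemma}

\begin{proof}
Consider $G \oplus \shO_X$ as a system of Hodge bundles with Higgs field $\xi$. Its
only saturated invariant subsheaf of rank one is $\shO_X$, so it is stable. By
\cite[Theorem~1 and Proposition~3.4]{Simpson88}, it has a Hermitian--Yang--Mills metric
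for which the two summands are orthogonal, and
\[
	(4c_2 - c_1^2) \cdot H^{n-2} = -G^2 \cdot H^{n-2} \geq 0,
\]
with equality only if the associated connection is projectively flat. Equality holds by
assumption. As in \cite[\S8]{Simpson88}, the connection preserves the form of signature
$(1,1)$ obtained by changing the sign of the metric on one summand. The line $G$ then
defines an equivariant period map $y \colon \tilde X \to \DD$, whose differential is
the Higgs field $\shT_X \to \Hom(G,\shO_X)$.
\end{proof}

The second rests on a theorem of Campana \cite[Theorems~5.1 and~7.8]{Campana}: on a
variety of Kodaira dimension zero, every complex linear representation of the
fundamental group has virtually abelian image.

\begin{lemma} \label{lem:fibers}
Let $x \colon \tilde X \to \PP^1$ be holomorphic and equivariant for
$\rho \colon \pi_1(X) \to \PGL_2(\CC)$. Suppose that the line bundle $G$ on $X$ defined
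by $x^*\Omega_{\PP^1}^1$ is nef and not numerically trivial. Let $X' \to X$ be
birational, and let $f \colon X' \to B$ be surjective with connected fibers, the very
general one having Kodaira dimension zero. Then on the general fiber of $f$, the
representation $\rho$ is trivial and $x$ is constant.
\end{lemma}

\begin{proof}
The image of $\rho$ is Zariski dense. If not, then after a finite \'etale covering it
fixes a point, say $\infty$. The form $dz$ on $\PP^1$ is then invariant up to a
character. Since $x$ is not constant, this gives $G \equiv -2x^*(\infty)$, contradicting
$G \cdot H^{n-1} > 0$.

Let $B^\circ \subseteq B$ be the locus over which $f$ is smooth. The fundamental group
of a fiber over $B^\circ$ has normal image in $\pi_1(f^{-1}B^\circ)$, and the latter
group surjects onto $\pi_1(X)$. The Zariski closure of the monodromy of the fiber is
therefore normal in $\PGL_2(\CC)$. It is virtually abelian by Campana's theorem, hence
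trivial. So $x$ induces a morphism from the fiber to $\PP^1$, and this morphism is
constant because $G$ is nef.
\end{proof}

\newpar

We now recall what is needed about Hodge modules. Let $B$ be a variety, and put
$\shA = \Sym \shT_B$. For a graded $\shA$-module $\shG$, the part of degree $j$ in
$\shG \Ltensor_{\shA} \shO_B$ is the complex
\[
	\Sp_j(\shG) = \Bigl[ \dotsb \to \shG_{j-2} \otimes \textstyle\bigwedge^2 \shT_B
		\to \shG_{j-1} \otimes \shT_B \to \shG_j \Bigr],
\]
which ends in cohomological degree zero. Suppose that $\shG$ is the associated graded of
the filtered right $\mathscr{D}$-module underlying a polarizable Hodge module. Saito's
vanishing theorem \cite[\S2.g]{Saito90} says that for $A$ ample,
\begin{equation} \label{eq:Saito}
	H^i \bigl( B, \Sp_j(\shG) \otimes A^{-1} \bigr) = 0
		\quad \text{for all $i < 0$ and all $j$.}
\end{equation}
We use Hodge modules with real coefficients. See \cite{PPS} for the theory in that
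setting, and \cite{Kim} for a proof of \eqref{eq:Saito} that allows even complex
coefficients.

Let $h \colon Z \to B$ be a morphism, with $\dim Z = n$. Form the complex of graded
$\shA$-modules
\[
	C_h = \derR h_* \Bigl[ h^*\shA_{\bullet-n} \to \Omega_Z^1 \otimes h^*\shA_{\bullet-n+1}
		\to \dotsb \to \Omega_Z^n \otimes h^*\shA_{\bullet} \Bigr],
\]
where the bracket sits in cohomological degrees $-n,\dotsc,0$, and its differential is
multiplication by $dh \in H^0(Z, \Omega_Z^1 \otimes h^*\shT_B)$. By Laumon's formula,
$C_h$ is, up to a shift in the grading, the associated graded of the direct image of
the constant Hodge module. Saito's direct image theorem
\cite[Th\'eor\`eme~5.3.1]{Saito88} therefore gives a splitting
\begin{equation} \label{eq:split}
	C_h \simeq \bigoplus_i \mathcal{H}^i(C_h)[-i]
\end{equation}
in the derived category of graded $\shA$-modules, and each $\mathcal{H}^i(C_h)$ is the
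associated graded of a polarizable Hodge module; see \cite{PS14,PS17}. We write
$\shG^h = \mathcal{H}^0(C_h)$. This module is zero in negative degrees, and
$\shG^h_0 = h_*\Omega_Z^n$.

\newpar

In the presence of a hyperbolic form, \eqref{eq:Saito} has the following variant.

\begin{lemma} \label{lem:vanishing}
Let $\xi \colon G \to \Omega_B^1$ be hyperbolic, and let $R$ be a line bundle on $B$
such that $R + kG$ is ample for some integer $k \geq 1$. Then
\[
	H^i \bigl( B, \Sp_j(\shG^h) \otimes R^{-1} \bigr) = 0
		\quad \text{for all $i < -1$ and all $j$.}
\]
\end{lemma}

\begin{proof}
Put $A = R + kG$. For $a \leq b$, let $\shV_{a,b} = G^a \oplus \dotsb \oplus G^b$ be
the graded $\shA$-module with $G^c$ in degree $-c$, on which $\shT_B$ acts through the
maps $\shT_B \otimes G^c \to G^{c-1}$ given by $\xi$ (and by zero on $G^a$). Call such
a module $\shV$ \emph{good} if
\[
	H^i \bigl( B, \Sp_j(\shG^h \otimes_{\shO_B} \shV) \otimes A^{-1} \bigr) = 0
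		\quad \text{for all $i < 0$ and all $j$,}
\]
where $\shT_B$ acts on the tensor product by the Leibniz rule.

The $2l$-th symmetric power of the standard variation of Hodge structure of weight one
on $\DD$ is equivariant for $\Aut \DD$. It thus induces a polarizable real variation
$\mathbb{V}_l$ on $B$. After rescaling the summands, the Higgs bundle of
$\mathbb{V}_l$ is $\shV_{-l,l}$. By the projection formula,
$\shG^h \otimes \shV_{-l,l}$ is, up to a shift in the grading, the associated graded of
the zeroth direct image of the Hodge module on $Z$ defined by $h^*\mathbb{V}_l$. So
$\shV_{-l,l}$ is good for all $l \geq 0$, by \eqref{eq:Saito}. The module
$G^{-k} = \shV_{-k,-k}$ is good as well, because $A + kG$ is ample. Now consider the
exact sequences
\begin{gather*}
	0 \to G^{-k} \to \shV_{-k,k-1} \to \shV_{-k+1,k-1} \to 0, \\
	0 \to \shV_{-k,k-1} \to \shV_{-k,k} \to G^k \to 0.
\end{gather*}
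The first shows that $\shV_{-k,k-1}$ is good. The second then shows that
$\Sp_j(\shG^h) \otimes G^k \otimes A^{-1}$ has no cohomology in degrees below $-1$.
\end{proof}

\newpar

Let $\shW$ be a vector bundle of rank $r$ on $B$, with a morphism
$\shW \to \Omega_B^1$. Denote by $p \colon \PP(\shW) \to B$ the projection, and put
$Z_{\shW} = Z \times_B \PP(\shW)$. We omit pullbacks to $Z_{\shW}$ from the notation.
If $\shE$ is a vector bundle of rank $n$ on $Z$ with a morphism $h^*\shW \to \shE$, the
induced map $\shO(-1) \to \shE$ defines a Koszul complex
\[
	\Kos(\shE) = \Bigl[ \shO(-n) \to \shE(-n+1) \to \dotsb \to \det \shE \Bigr]
\]
on $Z_{\shW}$, in degrees $-n,\dotsc,0$. It is exact over those points of $Z$ at which
$h^*\shW \to \shE$ is injective on fibers. The construction applies in particular to
$\shE = \Omega_Z^1$.

\begin{lemma} \label{lem:injective}
Let $R$ be a line bundle on $B$, and suppose that
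\[
	H^{-r} \bigl( B, \Sp_j(\shG^h) \otimes \Sym^{j-r} \shW \otimes \det \shW
		\otimes R^{-1} \bigr) = 0 \quad \text{for $r \leq j \leq n$.}
\]
Then the natural map
\[
	H^0 \bigl( Z, \Omega_Z^n \otimes h^*R^{-1} \bigr) \to
		H^0 \bigl( Z_{\shW}, \Kos(\Omega_Z^1) \otimes R^{-1} \bigr)
\]
is injective.
\end{lemma}

\begin{proof}
On $\PP(\shW)$, let $\shS = \bigoplus_{j=0}^n \shO(-j)$, with $\shO(-j)$ in degree
$-j$. The morphism $p^*\shT_B \to \shO(1)$ makes $\shS$ a graded $p^*\shA$-module, and
$\shS_0 = \shO$ is a submodule. In what follows, derived tensor products are taken over
$p^*\shA$. By flat base change and the projection formula,
\[
	\bigl( p^*C_h \Ltensor \shS_0 \bigr)_0 \to \bigl( p^*C_h \Ltensor \shS \bigr)_0
\]
is the derived direct image on $\PP(\shW)$ of the inclusion
$\Omega_Z^n \to \Kos(\Omega_Z^1)$. After twisting by $R^{-1}$ and taking $H^0$, it
becomes the map in the statement.

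The projection $C_h \to \shG^h$ from \eqref{eq:split} yields a commutative square
\[
\begin{array}{ccc}
	\bigl( p^*C_h \Ltensor \shS_0 \bigr)_0 & \longrightarrow
		& \bigl( p^*C_h \Ltensor \shS \bigr)_0 \\[2pt]
	\downarrow & & \downarrow \\[2pt]
	\bigl( p^*\shG^h \Ltensor \shS_0 \bigr)_0 & \longrightarrow
		& \bigl( p^*\shG^h \Ltensor \shS \bigr)_0.
\end{array}
\]
The left arrow is a map $p^*\derR h_*\Omega_Z^n \to p^*h_*\Omega_Z^n$ that is the
identity on $\mathcal{H}^0$. It therefore induces an isomorphism on $H^0$ after
twisting by $R^{-1}$, and it suffices to prove injectivity for the bottom arrow.

Filtering $\shS$ by degree, we see that the cone of the bottom arrow is an iterated
extension of the complexes $p^*\Sp_j(\shG^h) \otimes \shO(-j)$, for $1 \leq j \leq n$.
Now $\derR p_*\shO(-j)$ is zero for $1 \leq j < r$, and equals
$(\Sym^{j-r}\shW \otimes \det \shW)[1-r]$ for $j \geq r$. By hypothesis, the cone
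twisted by $R^{-1}$ thus has no hypercohomology in degree $-1$.
\end{proof}

\newpar

In case (III), the Koszul complex will not be exact everywhere. The next lemma allows
us to disregard a locus on which $G$ is numerically trivial.

\begin{lemma} \label{lem:big}
Let $A$ be a big $\QQ$-divisor on $B$, and let $G$ be nef and not numerically trivial.
Let $F$ be an effective divisor with smooth components, on each of which $G$ is
numerically trivial. Then $A + kG - F$ is big for $k \gg 0$.
\end{lemma}

\begin{proof}
Put $m = \dim B$. After decreasing $A$ and rescaling, we may assume that $A$ is very
ample. For fixed $k$ and $d \to \infty$, the dimension of $H^0(B, d(A+kG))$ is
asymptotic to $(A+kG)^m d^m/m!$, and $(A+kG)^m \geq k\, G \cdot A^{m-1} \geq k$.

Subtract $dF$ one prime component at a time. This takes $O(d)$ steps. At each step, the
dimension drops by at most $h^0(F_i, N)$, where $F_i$ is a component of $F$ and $N$ is
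a line bundle on it. The degree of $N$ with respect to $A$ is at most $Cd$, and the
constant $C$ is independent of $k$ because $G$ is numerically trivial on $F_i$. A
nonzero section of $N$ vanishes to order at most $Cd$ at a given point, so
$h^0(F_i,N) \leq (Cd+1)^{m-1}$. The total loss is thus at most $C'd^m$, with $C'$
independent of $k$. Any $k > m!\,C'$ will do.
\end{proof}

\newpar

We can now state the result that handles both (II) and (III). Let $h \colon Z \to B$ be
surjective, with $\dim Z = n$. Suppose we are given a vector bundle $\shW$ on $B$, a
vector bundle $\shE$ of rank $n$ on $Z$, and morphisms
\[
	\shW \to \Omega_B^1 \quad \text{and} \quad h^*\shW \to \shE \to \Omega_Z^1,
\]
subject to three conditions:
\begin{enumerate}[label=(\arabic*)]
\item The two resulting morphisms $h^*\shW \to \Omega_Z^1$ are equal.
\item $\shE \to \Omega_Z^1$ is generically an isomorphism.
\item $h^*A \preceq \det \shE$ for some big $\QQ$-divisor $A$ on $B$.
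\end{enumerate}
Let $\Sigma \subseteq Z$ be the closed set where $h^*\shW \to \shE$ is not injective on
fibers.

\begin{proposition} \label{prop:key}
Under these conditions, the following hold.
\begin{enumerate}[label=(\roman*)]
\item If $\shW$ is a line bundle and $\shW^{-1}$ is nef, then $\Sigma$ is nonempty.
\item Suppose that $G \to \Omega_B^1$ is hyperbolic, and that $\shW$ is an extension of
two line bundles $W_1, W_2$ such that $lG - W_1$ and $lG - W_2$ are nef for some
$l \geq 0$. Then $\Sigma$ contains a curve on which $h^*G$ has positive degree.
\end{enumerate}
\end{proposition}

\begin{proof}
If $B$ is a point, only (i) can occur, and $\Sigma = Z$. So let $\dim B > 0$, and
suppose that the conclusion fails. We are free to replace $B$ and $Z$ by compatible
alterations, and $\shW$, $\shE$, $G$ by their pullbacks. This preserves both the
hypotheses and the failure of the conclusion.

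In case (i), put $F = 0$ and $G = 0$. In case (ii), $G$ has degree zero on every curve
in $h(\Sigma)$, and so $h(\Sigma) \neq B$. After taking a log resolution of this set,
we may assume that $h(\Sigma)$ is contained in a divisor $F$ with smooth components, on
each of which $G$ is numerically trivial.

In both cases, $\Kos(\shE)$ is exact away from the preimage of $F$. Therefore
\[
	\varinjlim_c H^0 \bigl( Z_{\shW}, \Kos(\shE) \otimes (\det \shE)^{-1}(cF) \bigr) = 0.
\]
The last term of the complex in this formula is $\shO(cF)$. We can thus fix
$c \geq 0$ such that the canonical section $1_{cF}$ of $\shO(cF)$ has zero class in
hypercohomology. By functoriality, this remains true after further alterations, with
$F$ replaced by its pullback.

For some $k \geq 1$, the divisor $A + kG - cF$ is big. This is clear in case (i), and
is Lemma~\ref{lem:big} in case (ii). Choose an ample $\QQ$-divisor
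$A' \preceq A + kG - cF$. After a finite covering of $B$
\cite[Theorem~4.1.10]{Lazarsfeld}, we may assume that $A'$ is an ample line bundle. Put
$R = A' - kG$. Then $h^*(R + cF) \preceq \det \shE$. After extracting a root of a section
on an alteration of $Z$, we get a nonzero morphism
$(\det \shE)^{-1}(c\,h^*F) \to h^*R^{-1}$. Together with $\shE \to \Omega_Z^1$, it gives a
morphism of complexes
\[
	\Kos(\shE) \otimes (\det \shE)^{-1}(cF) \to \Kos(\Omega_Z^1) \otimes R^{-1}.
\]
By (2), the image of $1_{cF}$ is a nonzero section of $\Omega_Z^n \otimes h^*R^{-1}$.
By the choice of $c$, its class in hypercohomology is zero.

It remains to check the hypothesis of Lemma~\ref{lem:injective}, which then gives a
contradiction. In case (i), we have $r = 1$, and $R - j\shW$ is ample, so
\eqref{eq:Saito} applies. In case (ii), we have $r = 2$. The bundle
$\Sym^{j-2}\shW \otimes \det \shW \otimes R^{-1}$ is filtered by the inverses of line
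bundles $R - aW_1 - bW_2$ with $a,b \geq 1$. Each of those becomes ample after adding a
multiple of $G$, so Lemma~\ref{lem:vanishing} applies.
\end{proof}

\newpar

We return to the form $\omega$ on $X$, and settle case (II).

\begin{proposition} \label{prop:nef}
If $\kappa(X) \geq 0$ and $L$ is nef, then $\omega$ restricts to a nonzero form on the
general fiber of the Iitaka fibration.
\end{proposition}

\begin{proof}
Suppose not. By flattening, we can choose a model $f \colon X' \to B_0$ of the Iitaka
fibration that is equidimensional, with $B_0$ and the general fiber smooth, and with
$X'$ normal. Let $\mu \colon X' \to X$ be the birational morphism. The moving part of a
suitable pluricanonical system gives a big $\QQ$-divisor $A$ with
$f^*A \preceq \mu^*K_X$.

The general fiber maps into a leaf, so $\mu^*L$ is numerically trivial on it. Along
that fiber, $\mu^*\omega$ is a nonzero section of $\mu^*L$ tensored with the conormal
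bundle of the fiber, which is a trivial bundle. Hence $\mu^*L$ is trivial on the general
fiber, and $\mu^*L \simeq \shO(D)$ for a divisor $D$ that does not dominate $B_0$. As
$D$ is nef and $f$ is equidimensional with connected fibers, Zariski's lemma shows that
$D = f^*D_0$ for a $\QQ$-divisor $D_0$.

Take an alteration $B \to B_0$ on which $D_0$ pulls back to an integral divisor $Q$,
and let $Z$ be a resolution of the main component of $X' \times_{B_0} B$. We obtain an
alteration $\varphi \colon Z \to X$ and a morphism $h \colon Z \to B$ with connected
fibers, such that $\varphi^*L \simeq h^*Q$. In particular, $Q$ is nef. Over a dense open
subset of $B$, we have $\varphi^*\omega = h^*\theta$ for a section $\theta$ of
$\Omega_B^1(Q)$. The form $\theta$ has no poles, because $h$ is surjective and
$h^*\theta$ has none.

Now $\shW = \shO_B(-Q)$ and $\shE = \varphi^*\Omega_X^1$ satisfy (1)--(3). The set
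$\Sigma$ is empty since $\omega$ has no zeros. This contradicts
Proposition~\ref{prop:key}(i).
\end{proof}

\newpar

From here on we are in case (III). We first show that the functions $w_i$ can be chosen
to differ by M\"obius transformations. The Schwarzian derivatives $s_{ij}$ of the
$g_{ij}$ define a cocycle $s_{ij}(w_j)\, e_j^2$ with values in $L^{-2}$. We look for
holomorphic functions $u_i$ on $U_i$ such that
\begin{equation} \label{eq:Schwarz}
	u_i e_i^2 - u_j e_j^2 = s_{ij}(w_j)\, e_j^2
		\quad \text{and} \quad du_i \wedge dw_i = 0.
\end{equation}
By pulling back the covering and the data, we can pose the same problem on any variety
that maps to $X$. Solutions descend along birational morphisms.

\begin{lemma} \label{lem:surface}
Let $S \to X$ be a morphism from a surface on which $L$ is pseudoeffective but not nef.
Then \eqref{eq:Schwarz} has a solution on $S$.
\end{lemma}

\begin{proof}
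Write $L = P_0 + N$ for the Zariski decomposition on $S$. After blowing up, the support
of $N$ has simple normal crossings. From $L^2 = 0$ and $N \neq 0$, we get
$P_0^2 = -N^2 > 0$. The Kawamata--Viehweg vanishing theorem now gives
\begin{equation} \label{eq:KV}
	H^1 \bigl( S, L^{-k}(\lfloor kN \rfloor) \bigr) = 0 \quad \text{for $k \geq 1$.}
\end{equation}
Note also that $\omega \colon L^{-1} \to \Omega_S^1$ is nonzero, as $L$ is not flat on
$S$.

By \eqref{eq:KV} with $k=2$, the first equation in \eqref{eq:Schwarz} has a meromorphic
solution $(u_i)$ with poles bounded by $\lfloor 2N \rfloor$. Differentiating that
equation, we find
\[
	du_i \otimes e_i^2 - du_j \otimes e_j^2 = \omega(\tau_{ij}), \quad \text{where} \quad
	\tau_{ij} = \bigl( s_{ij}' - 2g_{ij}'g_{ij}''u_i \bigr) e_j^3.
\]
The $\tau_{ij}$ form a cocycle with values in
$L^{-3}(\lfloor 2N \rfloor) \subseteq L^{-3}(\lfloor 3N \rfloor)$. By \eqref{eq:KV} with
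$k = 3$, we have $\tau_{ij} = t_i - t_j$ for local sections $t_i$ of
$L^{-3}(\lfloor 3N \rfloor)$. The forms $du_i \otimes e_i^2 - \omega(t_i)$ then glue to a
morphism
\[
	\shO_S \bigl( 2L - \lfloor 3N \rfloor \bigr) \to \Omega_S^1(\log N_{\mathrm{red}}).
\]
Its source is big. Indeed, it is at least $2L - 3N = 2P_0 - N$, and
\[
	(2P_0 - N)^2 = 3P_0^2 > 0, \qquad (2P_0 - N) \cdot P_0 > 0.
\]
By the Bogomolov--Sommese theorem \cite[Corollary~6.9]{EV}, an invertible subsheaf of
the logarithmic one-forms has Iitaka dimension at most one. So the morphism is zero,
which gives $du_i \wedge dw_i = 0$.

It remains to show that the polar divisor $D \leq \lfloor 2N \rfloor$ of $(u_i)$ is
zero. Near a point $q \in D \cap U_i$, put $u = u_i$ and $v = w_i - w_i(q)$. Wherever
$dv \neq 0$, the function $u$ is locally a function of $v$. Hence every branch of $D$
through $q$ lies in $\{v = 0\}$. Among those branches, let $a/b$ be the largest ratio of
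the pole order of $u$ to the vanishing order of $v$. Then $u^b v^a$ is holomorphic, and
it is not identically zero on some branch. It is constant on that branch, because
$d(u^b v^a) \wedge dv = 0$. Thus $u^b v^a$ is a unit at $q$, and $u$ has no zeros near
$q$.

Consequently the $u_i e_i^2$ glue along $D$ to a nowhere vanishing section of
$L^{-2}(D)|_D$. Each component $D_l$ of $D$ maps into a leaf, so
$D \cdot D_l = 2L \cdot D_l = 0$. We now have $D^2 = D \cdot P_0 = 0$, and the Hodge
index theorem forces $D = 0$.
\end{proof}

\begin{lemma} \label{lem:develop}
There is a submersion $w \colon \tilde X \to \PP^1$, equivariant for a representation
$\rho \colon \pi_1(X) \to \PGL_2(\CC)$, such that $L^{-1} = w^*\Omega_{\PP^1}^1$ and
$\omega = dw$.
\end{lemma}

\begin{proof}
Choose an irreducible curve on which $L$ is negative. Let $X' \to X$ be a sequence of
point blowups after which its strict transform $C$ is smooth. By the Hodge index
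theorem, $L \cdot A^{n-1}$ is nonzero for every $A$ in the ample cone of $X'$. It is
positive near the pullback of $H$, hence on the whole cone. Fix an ample line bundle
$A$. By Bertini's theorem, there is a chain of smooth varieties
\[
	X' = T_n \supseteq T_{n-1} \supseteq \dotsb \supseteq T_2 \supseteq C,
\]
in which each $T_{k-1}$ is cut out on $T_k$ by as high a multiple of $A$ as we like. On
$T_2$, we have $L^2 = 0$ and $L \cdot A > 0$. So $L$ is pseudoeffective and not nef
there, and Lemma~\ref{lem:surface} solves \eqref{eq:Schwarz} on $T_2$.

Let $T = T_k$ and $T' = T_{k-1}$, with $k \geq 3$. For $T'$ sufficiently ample, Serre
vanishing and duality, together with the conormal sequence, show that
\begin{align*}
	H^1(T, L^{-2}) &\to H^1(T', L^{-2}) &&\text{is injective,} \\
	H^0(T, L^{-2}) &\to H^0(T', L^{-2}) &&\text{is surjective,} \\
	H^0(T, \Omega_T^2 \otimes L^{-1}) &\to H^0(T', \Omega_{T'}^2 \otimes L^{-1})
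		&&\text{is injective.}
\end{align*}
By the first two statements, a solution of \eqref{eq:Schwarz} on $T'$ extends to
functions $u_i$ that solve the first equation on $T$. The forms
$du_i \wedge dw_i \otimes e_i$ then glue to a section of $\Omega_T^2 \otimes L^{-1}$,
which is zero by the third statement. By induction, \eqref{eq:Schwarz} has a solution on
$X'$, and therefore on $X$.

Locally on $X$, the function $u_i$ depends only on $w_i$, so we can solve the
Schwarzian equation $\{w; w_i\} = -u_i$. By \eqref{eq:Schwarz}, these equations agree
on the overlaps. Their solutions are submersions to $\PP^1$, unique up to M\"obius
transformations. Analytic continuation of one solution gives $w$.
\end{proof}

\newpar

The failure of nefness also produces a second map with the same monodromy.

\begin{lemma} \label{lem:second}
There is a $\rho$-equivariant holomorphic map $x \colon \tilde X \to \PP^1$ whose
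differential $\xi \colon G = x^*\Omega_{\PP^1}^1 \to \Omega_X^1$ is hyperbolic.
\end{lemma}

\begin{proof}
The map $w$ is a section of the flat $\PP^1$-bundle defined by $\rho$. That bundle is
therefore $\PP(V)$ for a vector bundle $V$ of rank two. The section corresponds to a
line subbundle $V_w$, and $L = \Hom(V_w, V/V_w)$ is a quotient of $\End V$. Since
$\End V$ is flat, its real Chern classes vanish.

Suppose that $V$ is $H$-semistable. Then so is $\End V$, which is thus an iterated
extension of unitary flat bundles \cite[Theorem~2]{Simpson92}. This makes $\End V$ and
$L$ nef, contrary to (III).

Hence there is a saturated invertible subsheaf $\Lambda \subseteq V$ such that
$G = 2\Lambda - \det V$ satisfies $G \cdot H^{n-1} > 0$. The corresponding section of
$V \otimes \Lambda^{-1}$ vanishes on a subscheme $T$ that is empty or of pure
codimension two. Its class is $c_2(V \otimes \Lambda^{-1}) = G^2/4$, so
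$G^2 \cdot H^{n-2} \geq 0$. Away from $T$, the sheaf $\Lambda$ defines an equivariant map
$x$ with $x^*\Omega_{\PP^1}^1 = G$. This map is not constant, as $G$ is not flat. Its
differential extends across $T$ to a nonzero morphism $\xi \colon G \to \Omega_X^1$,
which is hyperbolic by Lemma~\ref{lem:Simpson}. In particular $G^2 = 0$, and so $T$ is
empty.
\end{proof}

The maps $x$ and $w$ are different, because $G$ and $L^{-1}$ have degrees of opposite
sign. The pullback of the diagonal $\Delta \subseteq \PP^1 \times \PP^1$ by $(x,w)$
therefore descends to an effective divisor $E$ on $X$. Put $P = G + E$. There are
equivariant isomorphisms $\shO(2\Delta) \simeq \shT_{\PP^1} \boxtimes \shT_{\PP^1}$ and
$\shO(\Delta)|_{\Delta} \simeq \shT_{\PP^1}$. They show that
\[
	L = G + 2E, \qquad 2P = L + G, \qquad P|_E \simeq \shO_E.
\]
Since $G$ is nef, it follows that $P$ is nef.

\newpar

The bundle $(x,w)^*\Omega_{\PP^1 \times \PP^1}^1(\log \Delta)$ descends to a vector bundle
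$\shW$ of rank two on $X$. The first projection gives an exact sequence
\begin{equation} \label{eq:W}
	0 \to G \to \shW \to L^{-1}(E) = P^{-1} \to 0.
\end{equation}
Let $\mu \colon Y \to X$ be a log resolution of $E$ that is an isomorphism outside $E$,
and put $D = (\mu^*E)_{\mathrm{red}}$. Pullback of forms gives a morphism
$\mu^*\shW \to \Omega_Y^1(\log D)$. Let $\Sigma_Y$ be the set where it is not injective
on fibers.

\begin{lemma} \label{lem:degeneracy}
The line bundle $\mu^*G$ has degree zero on every curve in $\Sigma_Y$.
\end{lemma}

\begin{proof}
Let $\Gamma \subseteq \Sigma_Y$ be an irreducible curve. The assertion is clear
whenever $x$ is locally constant on $\Gamma$.

Suppose first that $\Gamma \not\subseteq D$. Then $\xi \wedge \omega$ vanishes along
$C = \mu(\Gamma)$. Because $\omega$ has no zeros, $\xi|_C$ factors through a morphism
$G|_C \to L^{-1}|_C$. If this morphism is zero, then $x$ is locally constant on $C$. If
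it is not, then
\[
	0 \geq (L+G) \cdot C = 2\, G \cdot C + 2\, E \cdot C.
\]
Both terms on the right are nonnegative, so $G \cdot C = 0$.

Now suppose that $\Gamma \subseteq D$. Near a general point $q \in \Gamma$, choose an
affine coordinate on $\PP^1$ and put $t = w - x$. Then $dx$ and $dt/t$ form a frame of
$\mu^*\shW$, and some nontrivial combination $a\,dx + b\,dt/t$ vanishes in the fiber of
$\Omega_Y^1(\log D)$ at $q$. Taking the residue along a component of $D$ through $q$
gives $b = 0$. So $dx$ vanishes on the tangent space at $q$ of the stratum of $D$
containing $q$. That stratum contains a dense open subset of $\Gamma$, and hence $x$ is
locally constant on $\Gamma$.
\end{proof}

\newpar

To apply Proposition~\ref{prop:key}(ii), we have to descend these objects to the base
of a suitable fibration.

\begin{proposition} \label{prop:III}
In case \textup{(III)}, we have $\kappa(X) = -\infty$.
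\end{proposition}

\begin{proof}
Suppose that $\kappa(X) \geq 0$. Let $f \colon Y' \to B_0$ be a smooth model of the
Iitaka fibration of $K_X + E$, with $Y'$ mapping birationally to $Y$. We write $E$ also
for its pullback to $Y'$. The divisors $K_X + E$ and $K_{Y'} + E$ have the same section
ring. On a very general fiber $Y'_b$, the divisor $K_{Y'_b} + E|_{Y'_b}$ therefore has
Iitaka dimension zero. Both summands are $\QQ$-effective, so both have Iitaka dimension
zero.

By Lemma~\ref{lem:fibers}, $\rho$ is trivial and $x$ is constant on $Y'_b$. Then $w$
induces a morphism $Y'_b \to \PP^1$, and $E|_{Y'_b}$ is the pullback of a point. Hence
$w$ is constant as well. By continuity, the same is true on all fibers over the smooth
locus of $f$.

Choose a morphism $B \to Y'$ such that $B \to B_0$ is an alteration, and such that the
image of the induced map $\beta \colon B \to X$ is not contained in $E$. Let $Z$ be a
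resolution of the main component of $Y' \times_{B_0} B$, with its morphisms
\[
	h \colon Z \to B, \qquad \psi \colon Z \to Y, \qquad \varphi = \mu \circ \psi.
\]
Over a dense open subset of $B$, the morphism $h$ is smooth and has a section, along
which $\varphi$ and $\beta \circ h$ agree. Over this subset, parallel transport in the
fibers of $h$ identifies the pullbacks of our flat $\PP^1$-bundle by $\varphi$ and by
$\beta \circ h$, and it respects the sections $x$ and $w$. An isomorphism of flat
bundles on a dense Zariski-open subset extends to all of $Z$, and it still respects the
sections by continuity. Writing a subscript $B$ for pullback by $\beta$, we get
\[
	\varphi^*G = h^*G_B, \qquad \varphi^*E = h^*E_B, \qquad \varphi^*\shW = h^*\shW_B,
\]
compatibly with the maps to meromorphic one-forms. In particular,
$\beta^*\xi \colon G_B \to \Omega_B^1$ is nonzero, and therefore hyperbolic.

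Let $e \geq 1$ be an integer with $\mu^*E \leq eD$, and put $\ell = 2ne$. After further
alterations of $B$ and $Z$, we may assume that $E_B = \ell E'$ for an effective integral
divisor $E'$. Define
\[
	\shW' = \shW_B(-E') \quad \text{and} \quad
	\shE = \psi^*\Omega_Y^1(\log D) \otimes \shO_Z(-h^*E').
\]
Pullbacks of logarithmic forms have at most simple poles, and here the poles lie on the
supports of $E'$ and of $h^*E'$. We thus have regular morphisms $\shW' \to \Omega_B^1$
and $h^*\shW' \to \shE \to \Omega_Z^1$, and they satisfy (1) and (2). Moreover,
\[
	\det \shE = \psi^*(K_Y + D) - \tfrac{1}{2e}\varphi^*E
		\succeq \varphi^*\bigl( K_X + \tfrac{1}{2e}E \bigr)
		\succeq \tfrac{1}{2e}\varphi^*(K_X + E).
\]
By the choice of $f$, this gives (3).

According to \eqref{eq:W}, the bundle $\shW'$ is an extension of the line bundles
$W_1 = G_B - E'$ and $W_2 = -P_B - E'$. The class
\[
	G_B + E' \equiv \bigl( 1 - \tfrac{1}{\ell} \bigr) G_B + \tfrac{1}{\ell} P_B
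\]
is nef, and hence so are $2G_B - W_1$ and $2G_B - W_2$. Proposition~\ref{prop:key}(ii)
now gives a curve in $\Sigma = \psi^{-1}(\Sigma_Y)$ on which $\varphi^*G$ has positive
degree. This contradicts Lemma~\ref{lem:degeneracy}.
\end{proof}

\newpar

We can now conclude.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the three cases in \S\ref{par:setup}. In case (I), Lemma~\ref{lem:Simpson}
applies to $\omega \colon L^{-1} \to \Omega_X^1$, so $\omega$ is hyperbolic. By
Lemma~\ref{lem:fibers}, applied to the resulting map
$\tilde X \to \DD \subseteq \PP^1$, it restricts to zero on the general fiber of the
Iitaka fibration. This is (a). In case (II), Proposition~\ref{prop:nef} gives (b).
Case (III) is excluded by Proposition~\ref{prop:III}.
\end{proof}

\newpar

It may help to compare Proposition~\ref{prop:III} with the work of Viehweg and Zuo.
Suppose that $\rho$ and $x$ come from a curve, through a fibration $X \to C$. By
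Lemma~\ref{lem:degeneracy}, $\Sigma_Y$ lies in finitely many fibers. On a general fiber,
$w$ is then a morphism to $\PP^1$ that is smooth away from the single value $x$. By
\cite{VZ}, such a fiber has Kodaira dimension $-\infty$, and therefore so does $X$.

In general, the level sets of $x$ can be dense in $X$, as happens for irreducible
quotients of polydiscs, and there is no fiber to restrict to. Lemma~\ref{lem:vanishing}
takes the place of a vanishing theorem on the general level set, and Lemma~\ref{lem:big}
takes the place of discarding the finitely many bad fibers.

\end{document}
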